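# Voter Model Perturbations in One Dimension Are Ergodic at Arbitrarily Weak Noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the positive rates conjecture near every finite-range, mean-zero voter model on $\mathbb Z$, for noise whose two nucleation rates are comparable. The perturbation need not be attractive, reversible or symmetric, and the noise may be arbitrarily small compared with it. The relaxation time is at most of the order of the inverse noise, which is optimal. In this regime the dual branching-coalescing-killing walks may percolate, so we follow the interfaces forward in time instead. The key steps are an induction on scales showing that interfaces remain Brownian, and a sharp estimate on the survival of a nucleated droplet.

## 1 Introduction

**The model.** Fix $R\ge1$ and a function $p:\mathbb Z\to[0,\infty)$ supported in $[-R,R]\setminus\{0\}$. We assume that its support generates $\mathbb Z$ and that
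$$\sum_x xp(x)=0,\qquad \sum_x x^2p(x)=1 .$$
The second condition only fixes the unit of time. A spin system of range $R$ is given by a function $g:\{0,1\}^{[-R,R]}\to[0,\infty)$: in configuration $\eta$, site $x$ changes colour at rate $g(\eta(x+\cdot))$. The voter model has rates
$$g_p(\eta)=\sum_x p(x)1\{\eta(x)\ne\eta(0)\}.$$
For nearest-neighbour $p$ this is the zero-temperature Glauber dynamics of the Ising chain.

We consider arbitrary $g$ close to $g_p$. Such a perturbation has a boundary part, which acts where both colours are present, and a bulk noise, with nucleation rates
$$\delta_1=g(0,\dots,0),\qquad \delta_0=g(1,\dots,1),\qquad \delta=\max(\delta_0,\delta_1).$$

**Motivations.** The positive rates conjecture asserts that a one-dimensional, translation-invariant, finite-range system with positive rates is ergodic [Li]. Gray [Gr] proved it for attractive nearest-neighbour spin systems. Gács [Ga] disproved it in general by an elaborate construction, and it is still expected to hold for simple rules. Results at weak noise rely on special structure, such as particular cellular automata [MST], one-sided interactions [GM1], a positivity condition [GM2], or an invariant product measure [MT].

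The neighbourhood of the voter model is a natural test, since two absorbing states compete there on almost equal terms. Cox, Durrett and Perkins [CDP] developed the theory of voter model perturbations in dimension $d\ge3$. On the line, Mohylevskyy, Newman and Ravishankar [MNR] proved ergodicity for certain nearest-neighbour models by percolation methods. A boundary part of size $\varepsilon$ makes the dual coalescing walks branch, the noise kills them, and the system is ergodic if they die out.

Newman, Ravishankar and Schertzer [NRS1] showed that for $\delta\asymp\varepsilon^2$ these walks converge to the Brownian net with killing, which percolates when $\delta/\varepsilon^2$ is small. They used it in [NRS2] to construct the continuum voter model perturbation; see [SSY] for the net with general jumps. These limit theorems concern times of order $\varepsilon^{-2}$. They leave open what happens when a general perturbation is held fixed and the noise tends to zero.

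**Scaling of the parameters.** Three effects compete at length $L$ and time $L^2$.

- An interface may split into three. Three walks separate to distance $L$ with probability about $L^{-3}$, so the total effect is $\varepsilon L^{-1}$. This is the irrelevance of branching predicted by Cardy and Täuber [CT].
- The two kinds of interface may have different speeds. The effect is $L$ times the difference.
- About $\delta L^3$ droplets are nucleated, and each reaches size $L$ with probability about $1/L$. The effect is $\delta L^2$.

We control the first effect up to the scale at which one of the others becomes visible. That scale may be arbitrarily large compared with $1/\varepsilon$.

**Main results.**

**Theorem 1.1.** *For every $p$, $R$ and $K\ge1$ there are $\varepsilon_0,\gamma>0$ with the following property. Suppose that $\max|g-g_p|\le\varepsilon_0$ and $\min(\delta_0,\delta_1)\ge\delta/K>0$. Then the spin system has a unique invariant measure $\mu$. For every initial configuration, every finite $F\subset\mathbb Z$ and every $t\ge0$, its law at time $t$ on $F$ is within total variation distance*
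$$2|F|\,e^{-\gamma\delta t}$$
*of the marginal of $\mu$ on $F$.*

The order of the exponent is optimal, because the noisy voter model relaxes at rate $\delta_0+\delta_1$. Two special cases follow at once.

**Corollary 1.2.**
1. *Every spin system of range $R$ with positive rates that is invariant under exchanging the colours, and is close enough to the voter model, is exponentially ergodic.*
2. *Fix $q\in(0,1)$. Take any system of range $R$ with both constant configurations absorbing, close enough to the voter model. Resample each site from the Bernoulli$(q)$ law at rate $u$. The result is exponentially ergodic for all $0<u\le u_0$, where $u_0$ depends only on $p,R,q$.*

The second statement covers, for example, the Lotka–Volterra model of [NP] with competition parameters near $1$ and rare mutations.

We do not know whether $\varepsilon_0$ can be chosen independently of $K$. That would require ergodicity for non-attractive systems near the percolation threshold of [NRS1], where the favoured colour is almost never nucleated.

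**Outline.** Section 2 treats the dynamics without noise. The induction there proceeds by compactness, in the manner of Avellaneda and Lin [AL], and uses the renewal structure of the interface introduced by Cox and Durrett [CD]. Section 3 shows that the microscopic nucleations can be replaced by finitely many macroscopic ones. Section 4 verifies a finite-size criterion, of the kind used in [MS], and proves Theorem 1.1.

## 2 Interfaces Without Noise

Throughout, $\alpha=1/100$. Positive constants $C,c$ depend only on $p,R,K$ unless we say otherwise.

### 2.1 Graphical Construction

Since $g_p$ takes finitely many values, $g\ge(1-C\varepsilon_0)g_p$. After a linear time change we may therefore assume
$$g=g_p+g^\circ+\delta_11\{\eta\equiv0\}+\delta_01\{\eta\equiv1\},\qquad 0\le g^\circ,\delta_0,\delta_1\le\varepsilon ,$$
where $g^\circ$ vanishes on the constant patterns and $\varepsilon\to0$ as $\varepsilon_0\to0$. Each site $x$ carries independent Poisson marks of three kinds.

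- *Arrows*, at rate $p(y)$ for each $y$: site $x$ copies $x+y$.
- *Boundary marks*, at rate $\varepsilon$, with labels $U$ uniform on $[0,1]$: site $x$ flips if $\varepsilon U<g^\circ(\eta(x+\cdot))$.
- *Noise marks* of colour $i$, at rate $\delta_i$: site $x$ takes colour $i$ if all of $x+[-R,R]$ has colour $1-i$.

All initial configurations are run with the same marks. We write $\tilde\eta_t$ for the full process. The *flow* $\eta_t$ ignores the noise marks.

Let $\partial\eta=\{x+\frac12:\eta(x)\ne\eta(x+1)\}$ be the set of *interfaces*. A *$d$-block* is an interval $[jd,(j+1)d]$, and $n_d(\eta)$ counts the $d$-blocks that contain an interface. To *sample* $\eta$ with mesh $d$ is to replace it by $\eta(jd)$ on each $[jd,(j+1)d)$. This changes at most $n_d(\eta)$ blocks and leaves at most $n_d(\eta)$ interfaces.

For two flows, $\Delta_t$ is the set of sites where they disagree. If $\Delta_0\subset(-\infty,y]$, the *advance* of the right front in the frame $v$ is
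$$F_t=\sup_{u\le t}(\max\Delta_u-y-vu)_+ .$$
The left front is treated symmetrically. By comparison with a constant configuration, the extreme interfaces of a single flow are also fronts. A new disagreement lies within distance $R$ of an old one, so fronts move outward at most as fast as $R$ times a Poisson process. We call this the *Poisson bound*. To compare two processes that differ in several places, we often change one place at a time; we call this *telescoping*.

A configuration with exactly one interface is *sharp*. It is *up* if the $1$'s are on the right, and *down* otherwise. For the flow from a sharp configuration, let $X_t$ be the position of the sharp interface obtained by sorting the colours. It lies in the convex hull of $\partial\eta_t$. Put $w_\uparrow(r)=r^{-2}E[X_{r^2}-X_0]$ in the up case, define $w_\downarrow(r)$ likewise, and set
$$v(r)=\tfrac12\big(w_\downarrow(r)+w_\uparrow(r)\big),\qquad \beta(r)=\tfrac r2\big(w_\downarrow(r)-w_\uparrow(r)\big).$$
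Thus $\beta(r)>0$ means that colour $1$ is favoured.

### 2.2 Four Estimates at One Scale

We use three constants, chosen in this order: an absolute constant $A$ (Lemma 2.7), an integer $M\ge R$ (proof of Lemma 2.1), and $r_0\ge M$ (Proposition 2.8). Consider the following statements, each for all initial data.

- $(\mathrm L_r)$ There is a frame $v_r$ in which $E\exp(F_{r^2}/r)\le A$ for both fronts (taking $y=0$).
- $(\mathrm S_r)$ If $J$ is an interval of length at most $r/M$, then $P(\partial\eta_{r^2}\cap J\ne\emptyset)\le A/M$.
- $(\mathrm H_r)$ If $\operatorname{diam}\Delta_0\le r/M$, then $P(\Delta_{r^2}\neq\emptyset)\le A/M$.
- $(\mathrm T_r)$ If $|\partial\eta_0|$ is odd and $\operatorname{diam}\partial\eta_0\le r/M$, then $P(\eta_t\text{ is not sharp for any }t\le r^2)\le A/M^3$.

The system is *good up to* an integer $L>r_0$ if these hold for all integers $r_0\le r<L$. We then use the frame $v=v(L)$.

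**Lemma 2.1.** *If the system is good up to $L$, then $|\beta(L)|\le C$, and the following hold for $1\le d\le s\le L$.*

(a) *For both fronts and all $t$, $E\exp(F_t/s)\le C^{1+t/s^2}$.*

(b) *If $t\ge s^2$ and $|J|\le d$, then $P(\partial\eta_t\cap J\neq\emptyset)\le C(d/s)^{1-\alpha}$. Also $E\,n_d(\eta_{3s^2})\le C(s/d)^\alpha n_s(\eta_0)$.*

(c) *If $\operatorname{diam}\Delta_0\le d$, then $P(\Delta_{s^2}\neq\emptyset)\le C(d/s)^{1-\alpha}$.*

(d) *If $|\partial\eta_0|$ is odd and $\operatorname{diam}\partial\eta_0\le d$, the flow fails to become sharp by time $s^2$ with probability at most $C(d/s)^{3-\alpha}$.*

Part (a) has a two-sided form. If two flows initially agree on $[a,b]$, then
$$P\big(\text{they disagree in }[a+y+vu,\,b-y+vu]\text{ for some }u\le t\big)\le C^{1+t/s^2}e^{-y/s}.\tag{2.1}$$
To see this, compare each with the configuration that equals the first on $(-\infty,b]$ and the second on $[a,\infty)$. The same remark applies to $(\mathrm L_r)$.

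*Proof.* (a) The Markov property and $(\mathrm L_r)$ give $E\exp(F_t/r)\le(eA)^{1+t/r^2}$ in the frame $v_r$. Applied to a single interface at time $L^2$, this gives $|w_\uparrow(L)-v_r|+|w_\downarrow(L)-v_r|\le C/r$. Hence $|\beta(L)|\le C$, and changing the frame to $v(L)$ only changes the constant. Scales below $r_0$ are covered by the Poisson bound.

In the other parts we may assume $d\ge r_0$.

(b) For $J$ of length $r/M$, the estimates $(\mathrm S_r)$ and $(\mathrm L_r)$ give
$$P(\partial\eta_{r^2}\cap J\ne\emptyset)\le\sum_I k(I,J),\qquad k(I,J)=\min\big\{A/M,\ C_Ae^{-\operatorname{dist}(I+v_rr^2,J)/r}\big\}.\tag{2.2}$$
The sum is over the $r$-blocks that meet $\partial\eta_0$, and $C_A$ depends only on $A$. For $M$ large, the sum of $k$ over all $r$-blocks $I$ is at most $C_A'M^{-1}\log M\le M^{-1+\alpha}$. Likewise its sum over all $(r/M)$-blocks $J$ is at most $M^\alpha$.

Apply (2.2) successively with $r=M^kd,\dots,Md$, where $M^kd$ is the largest such scale below $s/2$. These steps take total time at most $s^2$, and we place them at the end of the time interval. The first bound follows. For the second, note also that by (2.1) the expected value of $n_s$ grows by at most a constant factor during the initial period.

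(c), (d) Let $G=\lceil\log^2M\rceil$ and $r=Md$. Stop at time $r^2$, or when the diameter exceeds $d+Gr$. By $(\mathrm L_r)$, the latter happens first with probability at most $2Ae^{-G/2}$. In either case the diameter on stopping is at most $2GMd$. So the disagreement has not disappeared ($k=1$), or the flow has not become sharp ($k=3$), with probability at most
$$AM^{-k}+2Ae^{-G/2}\le(2GM)^{-(k-\alpha)},$$
provided $M$ is large. Iterate with $d$ replaced by $2GMd$. ∎

The next lemma converts bounds on lifetimes into bounds on spatial extent.

**Lemma 2.2.** *Let $1\le d\le s\le L$ and $q\ge(d/s)^3$. Let $\sigma$ be a stopping time with $P(\sigma>u^2)\le q(s/u)^3$ for $d\le u\le s$, and let $y\ge s/4$. Then a front advances by $y$ before time $\sigma\wedge s^2$ with probability at most $Cqe^{-cy/s}$. The same holds for the inward movement of the ends of an interval on which two flows agree.*

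*Proof.* Split time at the points $(2^{-j}s)^2$ with $2^{-j}s\ge d$. In the period ending at $(2^{-j}s)^2$, allow an advance of $2^{-j/2}y/4$. These allowances sum to less than $y$. That period starts before $\sigma$ with probability at most $Cq8^j$. Given its past, the allowance is exceeded with probability at most $C\exp(-2^{j/2}y/(4s))$, by Lemma 2.1(a) or (2.1). Sum over $j$. ∎

Together with Lemma 2.1(c), this shows that if $\operatorname{diam}\Delta_0\le d\le s\le L$, then
$$\sup_{t\le s^2}E\operatorname{diam}\Delta_t+E\big[s+\operatorname{diam}\Delta_{s^2};\ \Delta_{s^2}\ne\emptyset\big]\le Cd^{1-\alpha}s^\alpha.\tag{2.3}$$

### 2.3 One Interface

Start from a sharp configuration. A *cycle* lasts until the flow has left that configuration and is sharp again. Its *size* at time $t$ is the larger of $\sqrt t$ and the greatest distance of an interface from $X_0+vu$ at times $u\le t$. To *truncate at level $d$* is to end the cycle when its size exceeds $d$, replacing the configuration by the sharp one at $X_t$. Let $\tau$ and $Y$ be the duration and displacement of a cycle. Because of the initial holding time, $E\tau\ge c$.

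**Lemma 2.3.** *Suppose the system is good up to $L$. For $1\le s\le L$, a cycle has size greater than $s$ with probability at most $Cs^{-3+\alpha}$. For cycles truncated at a level $1\le d\le L$,*
$$|E(Y-v\tau)|\le C(L^{-1}+d^{-2+\alpha}).$$

*Proof.* The first claim follows from Lemmas 2.1(d) and 2.2. In particular $\tau$ has bounded mean and $Y-v\tau$ has bounded variance.

Take $d=L$ large and $k=\lceil cL^2\rceil$ cycles, with $c$ small. With probability at least $3/4$, none is truncated, they end before time $L^2$, and the sum of the variables $Y-v\tau$ is within $CL$ of its mean. By Lemma 2.1(a), with probability at least $3/4$ we have $|X_t-X_0-vt|\le CL$ for all $t\le L^2$. So $k|E(Y-v\tau)|\le CL$. Lowering the level to $d$ changes the mean by at most $Cd^{-2+\alpha}$, by the tail bound. ∎

Call a sequence of systems, with scales $L=L_n\to\infty$, *admissible* in either of two cases.

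1. We have $\varepsilon_n\to0$, the $n$th system is good up to $L_n$, and $\beta(L_n)$ converges to some $\beta$.
2. Every system is the voter model. Here $X_t$ is a martingale, so $v=\beta=0$.

In *rescaled units* the point $(x,t)$ becomes $((x-vt)/L,\ t/L^2)$. For the rest of Section 2, statements about admissible sequences use these units.

We need two published facts about the voter model started from a sharp configuration. Modulo translations it is positive recurrent ([SS, Theorem 1]; see also [CD]). Its leftmost and rightmost interfaces converge in law, as diffusively rescaled paths, to standard Brownian motion [BMSV]. Both hold for every irreducible, mean-zero, finite-range kernel of variance one. By the first fact, the two limits coincide.

**Lemma 2.4.** *Along an admissible sequence, Lemma 2.1(a), (c) and the first bound of (b) hold. The largest cycle in a bounded time interval has size tending to $0$ in probability. The path $X-X_0$ converges to standard Brownian motion with drift $-\beta$ in the up case and $\beta$ in the down case.*

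*Proof.* In case 2, the statements on cycles and on $X$ follow from the two facts. The set $\Delta_t$ itself evolves as a voter model. Its cardinality is a martingale with steps $\pm1$ that jumps at rate at least $c$ until it vanishes, which gives (c). By duality, two neighbours disagree at lattice time $t$ with probability at most $Ct^{-1/2}$, which gives (b).

For (a), a front is dominated by an extreme interface. So for a fixed large $y$ and all large $s$, it advances by $ys$ within lattice time $s^2$ with probability at most $e^{-3y}$. Restarting after each such advance gives the exponential moment. Bounded $s$ is covered by the Poisson bound.

In case 1, truncate at level $L$. By Lemma 2.3 the sizes have bounded moments of order $5/2$, and the largest of $O(L^2)$ cycles is $o(L)$. Donsker's theorem for triangular arrays and the law of large numbers give convergence, along subsequences, to a Brownian motion with drift. The cycle converges in law to that of the voter model, so the limiting variance is $1$. Lemma 2.1(a) gives uniform integrability, so the definitions of $v(L)$ and $\beta(L)$ identify the drift. ∎

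### 2.4 Several Interfaces

Encode an ordered pair $\eta\le\eta'$ by the profile $\eta+\eta'\in\{0,1,2\}^{\mathbb Z}$. The *Brownian system* $\varphi_t$ is a step function $\mathbb R\to\{0,1,2\}$ with finitely many jumps. The jumps move as independent standard Brownian motions, with drift $-\beta$ for up-jumps and $\beta$ for down-jumps. When two meet, the interval between them disappears, so they annihilate or merge. A single configuration corresponds to values in $\{0,2\}$.

We use three properties, in which $A_0$ is an absolute constant.

**(B1)** For a single configuration and $\beta=0$, an interval $J$ contains a jump at time $t$ with probability at most $A_0|J|/\sqrt t$. Indeed, the jumps form a subset of coalescing Brownian motions.

**(B2)** In the same setting, suppose the jumps start in an interval of length $w$. At least three remain at time $t$ with probability at most $A_0(w/\sqrt t)^3$. Indeed, if the starting points are $x_1<\dots<x_k$, then for some $i$ the coalescing paths from $x_{i-1},x_i,x_k$ must not have met. By the Karlin–McGregor formula [KM], this has probability at most a constant times $(x_i-x_{i-1})w^2t^{-3/2}$.

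**(B3)** Each end of $\{\varphi_t=1\}$ follows one jump at a time. It is therefore a Brownian motion with drift at most $|\beta|$ in absolute value, apart from inward jumps. The two ends have independent noise. Hence a set of diameter $w$ survives to time $t$ with probability at most $Cw/\sqrt{t\wedge1}$. If $\beta=0$, this probability is at most $A_0w/\sqrt t$, and the advance $F_1$ of either end satisfies $Ee^{F_1}\le A_0$.

On the lattice we use the following approximation. Take an ordered pair whose profile has finitely many jumps, at mutual lattice distance at least $d$, where $C\le d\le L$. Attach to each jump an independent single-interface process of the same direction, with cycles truncated at level $d/20$. When two neighbouring positions $X$ come within distance $d/2$, delete the interval between them. Discard both processes if the outer values agree. Otherwise keep one that has the direction of the merged jump. We call this the *ideal process* with mesh $d$.

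The clusters of interfaces in the ideal process stay more than $2R+2$ apart, so they use disjoint marks. It is therefore distributed as the flow interrupted by *surgeries*, namely truncations and deletions. Each surgery changes each configuration on an interval of length at most $d$.

An *insertion* of colour $i$ overwrites a finite union of intervals with colour $i$ in both configurations.

**Lemma 2.5.** *Along an admissible sequence, start from ordered pairs whose step profiles converge, with distinct limiting jumps. Allow finitely many insertions, whose endpoints converge and whose times converge to distinct positive times. Fix finitely many other times. One can couple the pair with the Brownian system with these insertions so that, for every $\rho>0$, the following hold at those times with probability tending to $1$.*

- *The pair is the one encoded by $\varphi$ outside the $\rho$-neighbourhood of the jumps of $\varphi$.*
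- *The set $\Delta$ lies in the $\rho$-neighbourhood of $\{\varphi=1\}$.*

*Proof.* Run the ideal process with rescaled mesh $\rho'$. By Lemma 2.4, with probability tending to $1$ there is no truncation and every cluster has width $o(1)$. The positions converge to those of the Brownian system with deletions at distance $\rho'/2$. As $\rho'\to0$ this converges to $\varphi$. Indeed, almost surely the collisions occur at distinct times, none of them an observation or insertion time.

The number of surgeries is bounded. By Lemma 2.1(c), the disagreement caused by each one disappears within time $t_0$, except with probability $C(\rho'/\sqrt{t_0})^{1-\alpha}$. Telescope over the surgeries, and let $n\to\infty$, $\rho'\to0$ and $t_0\to0$ in this order. The flow then equals the ideal process at the observation times and at the first insertion time, with probability tending to $1$.

The inserted endpoints almost surely avoid the jumps of $\varphi$. Keep the surviving clusters, attach new processes to the new jumps, and continue. ∎

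For $\beta\ge0$ we also use the *biased voter model*. Each site copies each nearest neighbour at lattice rate $1/2$. It also takes the maximum of its own colour and that neighbour's at rate $\beta/L$. The jumps of an ordered pair are independent random walks until they meet. By Donsker's theorem, this model has the same limit as in Lemma 2.5, with $v=0$.

The next lemma reduces general configurations to step profiles.

**Lemma 2.6.** *Let $\eta$ be random, and suppose each interval of length $\rho$ meets $\partial\eta$ with probability at most $C_1\rho^{1-\alpha}$. Let $1\le W\le W'$ and $t_0\le T\wedge1$. Obtain $\eta^*$ by sampling $\eta$ with mesh $\rho$ on $[-W',W']$ and extending it by a constant on each side. The flows from $\eta$ and $\eta^*$ agree on $[-W,W]$ during $[t_0,T]$, except with probability*
$$CC_1W'\rho^{1-2\alpha}t_0^{-1/2}+C^{1+T}e^{W-W'}.$$
*If no interface of $\eta$ lies outside $[-W',W']$, the second term can be dropped and the agreement holds everywhere.*

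*Proof.* The cut at $\pm W'$ is controlled by (2.1). The expected number of changed blocks is at most $CC_1W'\rho^{-\alpha}$. Telescope over them and apply Lemma 2.1(c). ∎

By Lemma 2.1(b), this applies to the flow at any fixed positive time. The error can be made arbitrarily small, uniformly in $n$ and in the initial data. We anchor the grid in the moving frame. Then only finitely many sampled profiles can occur, so Lemma 2.5 applies uniformly to them.

### 2.5 Propagation of the Estimates

**Lemma 2.7.** *There is an absolute constant $A$ with the following property. Along any admissible sequence with $\beta=0$, the four estimates hold at $r=L_n$ for large $n$, with $A/2$ in place of $A$. Along any admissible sequence, for fixed $w,t>0$,*
$$\limsup_n\ \sup_{\operatorname{diam}\Delta_0\le w}P(\Delta_t\ne\emptyset)\le Cw/\sqrt{t\wedge1}.\tag{2.4}$$

*Proof.* Run the flow for a small time $\theta^2$. By Lemma 2.1(a), fronts advance by at most $\sqrt\theta$, except with probability $Ce^{-1/\sqrt\theta}$. Then sample, using Lemma 2.6 on a window that the fronts are unlikely to leave. A sampled pair need not be ordered, so we compare each of its members with their minimum. This gives two ordered pairs, and Lemma 2.5 applies to each. All errors can be made arbitrarily small.

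Now $(\mathrm S)$ follows from (B1), while $(\mathrm H)$ and (2.4) follow from (B3).

For $(\mathrm T)$, the sampled interfaces lie in an interval of length $3/M$. By (B2), the limit has a single jump at time $1/2$, except with probability $A_0(6/M)^3$. In that case the interfaces of the flow have diameter $o(1)$. By Lemma 2.1(c), from time $3/4$ on the flow agrees with a flow that is sharp at time $1/2$. The latter is sharp at some time in $[3/4,1]$, because its cycles are short.

For $(\mathrm L)$, Lemma 2.1(a) at scale $L/2$ bounds $Ee^{2F_1}$, so $e^{F_1}$ is uniformly integrable. Between consecutive times $k\theta^2\le1$ the front advances by at most $\sqrt\theta$, except with total probability $C\theta^{-2}e^{-1/\sqrt\theta}$. At those times it is controlled by the fronts of the two ordered pairs. Thus (B3) gives $\limsup Ee^{F_1}\le2A_0$.

A large multiple of $A_0$ serves as $A$. ∎

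**Proposition 2.8.** *One can choose $r_0$ and $\kappa_0>0$ so that the following holds for small $\varepsilon$. If $L>r_0$ and $|\beta(r)|<\kappa_0$ for all integers $r<L$, then the system is good up to $L$.*

*Proof.* Apply Lemma 2.7 to the voter model. This gives $r_0\ge M$ such that the voter model satisfies the four estimates, with $A/2$, for all $r\ge r_0$.

For fixed $r$, the Poisson bound shows that each estimate depends only on the marks in a bounded box, up to a uniformly small error. That box contains no boundary mark with probability tending to $1$ as $\varepsilon\to0$. So for each fixed $r\ge r_0$ the estimates hold with $A$ when $\varepsilon$ is small. The same argument shows that $\beta(r)\to0$.

If the proposition were false, there would be systems with $\varepsilon_n\to0$, and first failing scales $L_n$, such that $\beta(L_n)\to0$. By the preceding paragraph, $L_n\to\infty$. This is an admissible sequence with $\beta=0$, and Lemma 2.7 gives a contradiction. ∎

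## 3 Nucleation

In this section the system is good up to $L$ and $\varepsilon$ is small. Sections 3.1 and 3.2 use lattice units.

### 3.1 One Droplet

Flip the origin in a constant configuration. The *droplet* $\zeta_t$ is the set of sites of the new colour under the flow. Lemma 2.1(c) gives its survival exponent only up to $\alpha$. We need the sharp order, for both colours.

**Lemma 3.1.** *There is $\theta_0>0$ such that, for every power of two $s\le\theta_0L$,*
$$E|\zeta_{s^2}|\ge\tfrac12,\qquad E\,n_s(\zeta_{s^2})\le C/s .$$
*Consequently $P(\zeta_{s^2}\ne\emptyset)\le C/s$ for all $1\le s\le L$.*

*Proof.* Put $m(s)=E|\zeta_{s^2}|$ and $a(s)=s\,E\,n_s(\zeta_{s^2})$. Let $C\le s\le L/4$. Sample $\zeta_{4s^2}$ with mesh $d\le s$ to obtain $\zeta^*$, and put $N=n_d(\zeta_{4s^2})$. By Lemma 2.1(b),
$$EN\le C(s/d)^\alpha a(s)/s,\qquad \big|E|\zeta^*|-m(2s)\big|\le d\,EN.$$
We follow the flow from time $4s^2$ to time $16s^2$ in two ways.

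First, telescope from the empty droplet to $\zeta^*$, and then to $\zeta_{4s^2}$. This takes at most $|\zeta^*|/d+N$ block changes. By (2.3), each changes the expected final value of $n_{4s}$ by at most $C(d/s)^{1-\alpha}$. Hence
$$a(4s)\le C(s/d)^\alpha m(2s)+C(d/s)^{1-2\alpha}a(s).$$
Taking $d$ to be a small fixed fraction of $s$ gives
$$a(4s)\le Cm(2s)+\tfrac12a(s).\tag{3.1}$$

Second, take $d=\lceil s\max(s^{-1/10},s/L)\rceil$, and run the ideal process with mesh $d$ from $\zeta^*$. Given $N$, there are at most $N$ deletions. By Lemma 2.3, the expected number of truncations is at most $CNs^2d^{-3+\alpha}\le CN$. By (2.3), each surgery and each sampled block changes the expected final mass by at most $Cd^{1-\alpha}s^\alpha$.

The mass of the ideal droplet is the alternating sum of the positions $X$. Follow each position until its deletion or the final time. It starts at most $Cs^2$ cycles on average, and an unfinished cycle contributes at most $Cd$. By Wald's identity and Lemma 2.3, its mean displacement in the frame $v$ is at most
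$$Cs^2(L^{-1}+d^{-2+\alpha})+Cd\le Cd .$$
Up and down interfaces are equally numerous and are deleted in pairs, so the terms involving $v$ cancel. Each deletion removes length at most $d$. Adding all contributions gives
$$|m(4s)-m(2s)|\le Cd^{1-\alpha}s^\alpha EN\le Ca(s)\big(s^{-1/10}+s/L\big)^{1-2\alpha}.\tag{3.2}$$

As long as $m\le2$ at the earlier dyadic scales, (3.1) keeps $a$ below a fixed constant. Choose $s_0$ large and $\theta_0$ small so that the right sides of (3.2) then sum to at most $1/4$ over dyadic $s\in[s_0,\theta_0L]$. For the voter model $m\equiv1$. So $|m(s)-1|\le1/4$ for $s\le4s_0$ when $\varepsilon$ is small. Induction gives $1/2\le m\le2$ and $a\le C$ up to scale $\theta_0L$. The last claim follows because the survival probability decreases with time. ∎

Now flip a site $x$ in an arbitrary configuration $\eta$, and put $D=\operatorname{dist}(x,\partial\eta)$. The *tube* of radius $y$ is $\{(z,t):|z-x-vt|\le y\}$.

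**Lemma 3.2.**

(a) *Let $1\le s\le L$ and $s\le y\le D$. Consider the isolated droplet born at $x$. The probability that, before time $s^2$ and while it is alive, either it leaves the tube of radius $y/4$ or $\eta_t$ ceases to be constant on the tube of radius $3y/4$, is at most $Cs^{-1}e^{-cy/s}$. This holds whether the droplet uses the same marks as $\eta_t$ or independent ones.*

(b) *Let $\Delta_t$ be the disagreement caused by the flip, and let $s=1\vee\sqrt t\le L$. For every interval $J$,*
$$P(\Delta_t\cap J\ne\emptyset)\le Cs^{-1}(1+s/D)^\alpha e^{-c\operatorname{dist}(x+vt,J)/s}.$$

*Proof.* Part (a) is Lemma 2.2, with $\sigma$ the lifetime of the droplet and $q=C/s$.

For (b), we first show that $P(\Delta_{s^2}\neq\emptyset)\le Cs^{-1}(1+s/D)^\alpha$. Put $d=\min(D,s/2)$. For bounded $d$ this is Lemma 2.1(c). Otherwise, stop at time $d^2$ or at the event in (a), taken with $s=y=d$. Until then $\Delta$ equals the isolated droplet. It is alive on stopping with probability at most $C/d$, and it has diameter at most $d$. By Lemma 2.1(c), it then survives to time $s^2$ with probability at most $C(d/s)^{1-\alpha}$. This proves the claim, and Lemma 2.2 supplies the spatial decay. ∎

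### 3.2 Many Droplets

We allow the noise to be switched off outside any deterministic space-time region.

**Lemma 3.3.** *There is $\kappa_1>0$ such that the following hold if $\delta L^2\le\kappa_1$, for all initial data, all noise regions, $1\le s\le L$ and $|J|\ge1$.*

(a) *For $t\le s^2$, $P(\tilde\eta_t\neq\eta_t\text{ somewhere in }J)\le C\delta s(|J|+s)$.*

(b) *For $t\ge s^2$, $P(\partial\tilde\eta_t\cap J\neq\emptyset)\le C(|J|/s)^{1-\alpha}$.*

(c) *Suppose two noisy processes initially agree on $[a,b]$, and their noise regions agree where $x-vt\in[a,b]$. At any given time $t$ they agree on $[a+y+vt,b-y+vt]$, except with probability $C^{1+t/L^2}e^{-y/L}$.*

*Proof.* Let $\Gamma\ge1$ be the best constant in (b). It is at most $L$. Telescope over the noise marks in order of time, using the flow after the last mark retained. By the Poisson bound it suffices to do this for bounded noise regions.

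For a mark at $(x,u)$, let $D$ be the distance from $x$ to $\partial\tilde\eta_u$. The definition of $\Gamma$ gives $ED^{-\alpha}\le C\Gamma u^{-\alpha/2}$. Apply Lemma 3.2(b) and sum over $x$. The probability in (a) is at most
$$C\Gamma\delta\int_0^t\Big(\frac{|J|}{\sqrt{t-u}}+1\Big)\Big(\frac{s^2}{u}\Big)^{\alpha/2}du\le C\Gamma\delta s(|J|+s).$$

It follows that (2.2) holds for the noisy process with an extra term $C\Gamma\delta r^2$. Repeat the iteration in Lemma 2.1(b), with $r_j=M^jd$ and $d=|J|\vee r_0$. The extra terms contribute
$$C\Gamma\delta\sum_{j\le k}M^{-j(1-\alpha)}r_j^2\le C\Gamma\delta L^2(d/s)^{1-\alpha}.$$
Thus $\Gamma\le C+C\Gamma\kappa_1$. For small $\kappa_1$, this proves (a) and (b).

For (c), it suffices to treat one side. Consider pairs whose initial data and noise regions agree where $x-vt>y$, and put $F=(\max\tilde\Delta_t-y-vt)_+$. Let $Q(r)$ be the supremum of $Ee^{F/r}$ over all such pairs, all $y$, and $t\le r^2$. The Markov property gives $Ee^{F/r}\le Q(r)^4$ for $t\le4r^2$.

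Split according to whether $F\le2rj$. On that event, compare both processes with their flows on $[y+vt,\,y+vt+2rj]$, using (a). For $2r\le L$ this gives
$$Q(2r)\le C_2+Cje^j\kappa_1+Q(r)^4e^{-j},$$
where $C_2$ bounds both the noiseless moment and $Q(1)$. Choose $j$ with $(3C_2)^4e^{-j}\le C_2$, and then $\kappa_1$ small. Induction gives $Q(r)\le3C_2$ for dyadic $r\le L$. Iterating in time proves (c). ∎

### 3.3 From Noise Marks to Insertions

Fix a small $\theta>0$. Let $s$ be the power of two in $(\theta L/2,\theta L]$. Sample the droplet of colour $i$ at time $s^2$ with mesh $d=\lceil\theta^2L\rceil$. Replace the result by $\emptyset$ if it is not within distance $\sqrt\theta L/2$ of $vs^2$. Call this random set of sites $\Sigma_i$. It has a bounded number of possible shapes.

Lemmas 3.1 and 2.1(b) give $E\,n_d(\zeta_{s^2})\le C\theta^{-1-\alpha}/L$. So sampling changes the expected mass by at most $C\theta^{1-\alpha}$. With Lemma 3.2(a), for small $\theta$ and large $L$ we get
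$$E[\theta L+\operatorname{diam}\Sigma_i;\ \Sigma_i\ne\emptyset]\le C,\qquad E|\Sigma_i|\ge\tfrac14.\tag{3.3}$$

In the *insertion process*, a noise mark of colour $i$ at $x$ has no immediate effect. After a delay $s^2$, it inserts colour $i$ on $x+\Sigma_i$, using an independent copy of $\Sigma_i$.

From now on we use rescaled units, except that $|\Sigma_i|$ still counts sites. The delay is $h=s^2/L^2\le\theta^2$.

**Lemma 3.4.** *Take an admissible sequence with $\delta L^2\le\kappa_1$. Restrict the noise to $[-W,W]$, where $W=W_n\ge1$ and $\Lambda=\delta L^2W$ is bounded. Let $\mu_t$ and $\nu_t$ be the laws of a noisy pair and of the insertion pair, started from the same arbitrary data. Then*
$$\limsup_n\Lambda^{-1}\|\mu_T-\nu_T\|_{TV}\le C'\theta^{1/4},$$
*where $C'$ may depend on $T$ and $\sup\Lambda$, but not on $\theta$.*

*Proof.* Let $P_t$ be the semigroup of the flow on pairs. Let $N_u$ be the generator of the noise marks at time $u$, and $N'_u$ that of the insertions they produce. Duhamel's formula gives
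$$\mu_t=\mu_0P_t+\int_0^t\mu_uN_uP_{t-u}\,du,\qquad \nu_t=\mu_0P_t+\int_0^{t-h}\nu_{u+h}N'_uP_{t-u-h}\,du .$$
Marks fall at rate at most $C\Lambda L$. Write $\bar u=u\wedge1$. We need three estimates.

(i) Lemmas 3.2(b) and 3.3(b) give $\|\mu_uN_uP_w\|\le C\Lambda\bar w^{-1/2}\bar u^{-\alpha/2}$. So the part $u>t-h$ of the first integral is at most $C\Lambda\theta^{1-\alpha}$. The same bound holds for $\|\mu_{u+h}-\mu_uP_h\|$.

(ii) As an operator on signed measures, $N'_uP_w$ has norm at most $\Lambda k_n(w)$, where
$$k_n\le C/\theta,\qquad \limsup_n k_n(w)\le C\bar w^{-1/2}.$$
The first bound follows from (3.3). For the second, apply (2.4) to each possible shape and then use (3.3).

(iii) We claim that
$$\|\mu_uN_uP_{h+w}-\mu_uP_hN'_uP_w\|\le C\Lambda\theta^{1/4}(\bar u\bar w)^{-1/2}.$$
Consider one mark. Let $D$ be its rescaled distance to the nearest interface of either configuration.

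Suppose that $D\ge\sqrt\theta$. Drive the isolated droplet by an independent family of marks. Drive the flipped pair by that family inside the tube of radius $\sqrt\theta/2$, until the droplet dies, the event of Lemma 3.2(a) occurs, or time $h$ has passed. Elsewhere and afterwards, use the marks of the unflipped pair. The switch is predictable, so the flipped pair has the correct law.

Except with probability $C(\theta L)^{-1}e^{-c/\sqrt\theta}$, the flipped pair after time $h$ equals the unflipped pair overwritten by the droplet. By Lemma 2.1(c), sampling the droplet has an effect after a further time $w$ with probability at most
$$C\theta^{-1-\alpha}L^{-1}(\theta^2/\sqrt{\bar w})^{1-\alpha}\le CL^{-1}\theta^{1-3\alpha}\bar w^{-1/2}.$$

If $D<\sqrt\theta$, we bound the two effects separately. The flip has an effect with probability at most $CL^{-1}\bar w^{-1/2}D^{-\alpha}$, by Lemma 3.2(b). The insertion has an effect with probability at most $CL^{-1}\bar w^{-1/2}\theta^{-\alpha}$, by Lemma 2.1(c) and (3.3). Lemma 3.3(b) gives
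$$E[D^{-\alpha}+\theta^{-\alpha};\ D<\sqrt\theta]\le C\bar u^{-1/2}\theta^{1/4}.$$
Summing over marks proves the claim.

Put $e_n(t)=\Lambda^{-1}\|\mu_t-\nu_t\|$. The three estimates give, for $t\le T$,
$$e_n(t)\le C'\theta^{1/4}+\Lambda\int_0^tk_n(t-u)\big(e_n(u)+C\theta^{1-\alpha}\big)du .$$
Since $k_n\le C/\theta$, the functions $e_n$ are uniformly bounded for fixed $\theta$. By Fatou's lemma, $\limsup e_n$ satisfies the same inequality with kernel $C\bar w^{-1/2}$. Iterating once produces a bounded kernel, and Gronwall's lemma finishes the proof. ∎

## 4 Ergodicity

Put $\kappa=\min(\kappa_0,\kappa_1/4)$ and define
$$L=\min\{r\in\mathbb N:\ |\beta(r)|\ge\kappa\ \text{ or }\ \delta r^2\ge\kappa\},\qquad \lambda=\delta L^2.$$
As $\varepsilon\to0$ we have $L\to\infty$. For small $\varepsilon$, the system is good up to $L$ by Proposition 2.8, and $\lambda\le\kappa_1$. So Section 3 applies. We continue to use rescaled units.

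### 4.1 Step 1: A Finite-Size Criterion

Let $\psi(t,T)$ be the supremum of $P(\tilde\Delta_t\cap J\ne\emptyset)$ over all initial pairs and all intervals $J$ of length $T$.

**Lemma 4.1.** *There is $\psi_0>0$ such that, if $\psi(T,T)\le\psi_0$ for some $T\ge1$, then $\psi(kT,T)\le2^{-k}$ for all $k$.*

*Proof.* Tile the line by intervals $I_j$ of length $T$, with $I_0=J$. Condition on the pair at time $kT$. Suppose the nearest interval containing a disagreement is $I_j$. By Lemma 3.3(c), there is a disagreement in $J$ at time $(k+1)T$ with probability at most
$$\min\big(\psi_0,\ C^{1+T}e^{-(|j|-1)T}\big)\le\min\big(\psi_0,\ C^2e^{1-|j|}\big).$$
For small $\psi_0$ these numbers sum to at most $1/2$. Hence $\psi((k+1)T,T)\le\psi(kT,T)/2$. ∎

In the next two steps we consider a sequence of systems with $\varepsilon_n\to0$, $\beta(L_n)\to\beta$ and $\lambda_n\to\lambda_\infty$. It is admissible. Exchanging the colours if necessary, we assume $\beta\ge0$. By the definition of $L$, either $\lambda_\infty>0$, or $\lambda_\infty=0$ and $\beta\ge\kappa$.

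### 4.2 Step 2: The Diffusive Regime

**Proposition 4.2.** *If $\lambda_\infty>0$, there is $T\ge1$ such that $\psi(T,T)\le\psi_0$ for all large $n$.*

*Proof.* We first show that, for fixed $T$,
$$\limsup_n\ \sup_{\eta,\eta',x}P\big(\tilde\eta_T(x)\ne\tilde\eta'_T(x)\big)\le2e^{-\lambda_\infty T/(4K)}.\tag{4.1}$$
By the triangle inequality and translation invariance, it suffices to prove this without the factor $2$ when $\eta\equiv0$ and $x$ is nearest to the origin.

Switch off the noise outside $[-W,W]$, and make $\eta'$ constant on each side of that interval. By Lemma 3.3(c) this costs $C^{1+T}e^{-W}$. Next pass to the insertion process, at a cost $C'\theta^{1/4}$ by Lemma 3.4.

No insertion occurs before time $h$. At time $h/2$ the first configuration is still $0$, and the interfaces of the second lie in a bounded window with high probability. Sample it, using Lemma 2.6 with $t_0=h/2$. We now have an ordered step pair, and Poisson insertions of bounded intensity with finitely many shapes. Along a subsequence, these data converge in law. By Lemma 2.5 and the remark following it, the limiting probability of disagreement equals that for the biased voter model with the same rescaled insertions.

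For that model we use the dual branching-coalescing walks with killing, as in [MNR, NRS1]. Trace paths backward from $(0,T)$. A path must follow the copying arrows, may follow the additional arrows, and stops when it enters an insertion. The site has colour $1$ exactly when some path ends in an insertion of colour $1$, or reaches a $1$ at the starting time. Disagreement therefore requires that some path reach the starting time and that none end in an insertion of colour $1$.

While a path is present in $[-W+1,W-1]$ at a time after $h$, such insertions hit the set of paths at rate at least
$$\delta_1L^2E|\Sigma_1|\ge\lambda/(4K).$$
The paths are confined between two random walks with drifts $\pm\beta$. They leave that window with probability tending to $0$ as $W\to\infty$. Letting $n\to\infty$, then $\theta\to0$, then $W\to\infty$, proves (4.1).

We now pass from one site to the window $[-T,T]$. Put $t_0=T^{-4}$ and $\rho=T^{-20}$. At time $T-t_0$, sample both configurations with mesh $\rho$ on $[-2T,2T]$. They agree on the window at time $T$ unless one of three things happens: they differ at a grid point, the sampling has an effect, or the remaining noise has an effect. By (4.1), Lemma 2.6 and Lemma 3.3(a), (b),
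$$\limsup_n\psi(T,T)\le CT\rho^{-1}e^{-\lambda_\infty(T-1)/(4K)}+C\big(T\rho^{1-2\alpha}t_0^{-1/2}+e^{-T}\big)+CT\sqrt{t_0}.$$
This tends to $0$ as $T\to\infty$. ∎

### 4.3 Step 3: The Ballistic Regime

Now suppose that $\lambda\to0$ and $\beta\ge\kappa$, and put $\ell=\lambda^{-1/2}$. We show that colour $1$ is nucleated and takes over in a time of order $\ell$.

**Lemma 4.3.** *There are $C_3\geq1$ and $c_1\in(0,1)$ such that the following holds for large $n$. If $j\ge1$ is an integer, $B\ge C_3j$ and $\tilde\eta_0\equiv1$ on $[-B,B]$, then $\tilde\eta_j\equiv1$ on $[-B-c_1j,B+c_1j]$, except with probability $C(e^{-cj}+\lambda B^2)$.*

*Proof.* First consider the flow from a configuration equal to $1$ on the negative half-line. Let $G_t$ be the position of its leftmost $0$. Sample at a small time, as in Lemma 2.7. In the Brownian system, the right end of the leftmost interval is a Brownian motion with drift $\beta$, apart from jumps to the right.

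Put $b=\min(\beta,1)/2$. Lemma 2.1(a) gives uniform integrability, so
$$\limsup_n\sup Ee^{-bG_1}\le e^{b^2/2-b\beta}<e^{-b\beta/2}.$$
Iterating gives $P(G_j\le\beta j/4)\le e^{-b\beta j/4}$ for large $n$.

Now let $\eta_0\equiv1$ on $[-B,B]$. Filling $(-\infty,-B]$ with $1$'s affects $[0,\infty)$ at time $j$ with probability at most $C^{1+j}e^{-B}$. The mirror statement also holds. For large $C_3$, this proves the claim for the flow.

To restore the noise, telescope over the $j$ unit periods. In each period, the noise affects $[-4B,4B]$ with probability at most $C\lambda B$, by Lemma 3.3(a). An effect outside that interval reaches $[-2B,2B]$ with probability at most $C^{1+j}e^{-2B}$, by (2.1). ∎

**Lemma 4.4.** *For each fixed $B_0$ there is $c_2>0$ such that the following holds for large $n$. From any configuration, with probability at least $c_2/\ell$, the process at time $2$ equals $1$ on some interval of radius $B_0$ centred in $[-\ell/2,\ell/2]$.*

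*Proof.* Restrict the noise to $[-\ell,\ell]$. By Lemma 3.3(c), this costs $o(1/\ell)$. Then $\Lambda=1/\ell$, and passing to the insertion process costs $C'\theta^{1/4}/\ell$.

The expected number of nonempty insertions tends to $0$. Consider the event that there is exactly one, of colour $1$, at a time in $[1/2,1]$ and centred in $[-\ell/4,\ell/4]$. Given its shape $\Sigma$, we claim that the interval of radius $B_0$ around its centre is filled with $1$'s at time $2$ with probability at least $c'|\Sigma|/L-o(1)$. Here $c'$ depends on $B_0$ but not on $\theta$.

Sample around the insertion at time $1/4$. By Lemmas 2.5 and 2.6 and by (2.1), it suffices to check the claim for the biased voter model and radius $B_0+1$. That model dominates the nearest-neighbour voter model. With probability bounded below, the backward walks from the two ends of the interval coalesce within time $1/2$ and stay in a bounded window. By the local limit theorem, the resulting walk then lands in $\Sigma$ with probability at least a constant times $|\Sigma|/L$. Nearest-neighbour walks do not cross, so the whole interval has colour $1$. This proves the claim.

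Now sum over insertions, using $\delta_1\ge\delta/K$ and (3.3). The total probability is at least $(c''-o(1))/\ell$, with $c''>0$ independent of $\theta$. Choose $\theta$ with $C'\theta^{1/4}<c''/2$. ∎

**Proposition 4.5.** *There is $K_2$ such that $T=\lceil K_2\ell\rceil$ satisfies $\psi(T,T)\le\psi_0$ for all large $n$.*

*Proof.* Fix a small $\xi>0$. Apply Lemma 4.3 repeatedly with $j=\lfloor B/C_3\rfloor$. The radii grow geometrically. So if $B_0$ is large, an interval of $1$'s of radius $B_0$ grows to radius $\log^3\ell$ within time $C\log^3\ell$, with probability at least $1/2$.

By Lemma 4.4 and the Markov property, each period of length $4\ell$ produces such a large interval with conditional probability bounded below. Hence there is $K_1$ such that, with probability at least $1-\xi$, one appears at an integer time before $K_1\ell$, centred in $[-\ell/2,\ell/2]$. Call it the *seed*. Fix $K_2\ge4K_1+4/c_1$.

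Put $j=\lceil\log^2\ell\rceil$. Consider the grid with spatial spacing $c_1j$ and with rows at the times $T,T-j,T-2j,\dots$. One more application of Lemma 4.3, with duration in $[j,2j)$, carries the seed to a row with probability tending to $1$.

Call a grid site *full* if the process equals $1$ within distance $C_3j$ of it. Call it a *fault* if it is full but one of its three nearest sites in the next row is not. By Lemma 4.3, each site is a fault with probability at most $Cj^2/\ell^2$. The expected number of faults in $[-T,T]\times[0,T]$ is therefore at most $CK_2^2$. Choose $m$, independently of $n$, so that there are at most $m$ faults with probability at least $1-\xi$. With probability tending to $1$, none lies in the last $m+1$ rows.

The seed contains $m+1$ consecutive full sites. Take any site of the last row in $[-c_1T/4,c_1T/4]$. There is a grid path, with steps in $\{-1,0,1\}$, from the first of those full sites to the same spatial position $m$ rows before the end. Its $m+1$ consecutive translates are disjoint, so one of them contains no fault. The last rows contain no fault either, so the chosen site is full.

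Thus, from any initial configuration, $\tilde\eta_T\equiv1$ on $[-c_1T/4,c_1T/4]$ with probability at least $1-3\xi$. An interval of length $T$ is covered by at most $2/c_1+1$ translates of this one. Applying the bound to both configurations gives $\psi(T,T)\le6\xi(2/c_1+1)$. This is at most $\psi_0$ for small $\xi$. ∎

### 4.4 Step 4: Conclusion

**Proof of Theorem 1.1.** We claim that there is $T_*<\infty$ such that, for small $\varepsilon$, every system in the theorem has some $T\ge1$ with
$$\psi(T,T)\le\psi_0\qquad\text{and}\qquad T\lambda\le T_* .$$
If not, choose systems with $\varepsilon_n\to0$ for which this fails with $T_*=n$. Both $\beta(L_n)$ and $\lambda_n$ are bounded, so they converge along a subsequence. Proposition 4.2 or Proposition 4.5 then supplies a suitable $T$. In the first case $T\lambda$ is bounded, and in the second it tends to $0$. This is a contradiction.

In lattice units, the rescaled time $T$ equals $TL^2\le T_*/\delta$. Lemma 4.1 and the Markov property give, for all $\eta,\eta',x$ and $t$,
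$$P\big(\tilde\eta_t(x)\neq\tilde\eta'_t(x)\big)\le2\cdot2^{-\delta t/T_*}.$$
An invariant measure $\mu$ exists by compactness. Take $\eta'$ with law $\mu$ and sum over $x\in F$. This proves the bound in the theorem, and hence uniqueness. ∎

## 5 List of Main Symbols

| Symbol | Meaning | Section |
|---|---|---|
| $g,\ g_p$ | Flip rates, voter rates | 1 |
| $\delta_0,\ \delta_1,\ \delta$ | Nucleation rates and their maximum | 1 |
| $\eta_t,\ \tilde\eta_t$ | Flow without noise, noisy process | 2.1 |
| $\partial\eta,\ n_d(\eta)$ | Interfaces, number of blocks containing one | 2.1 |
| $\Delta_t,\ F_t$ | Disagreement set, advance of a front | 2.1 |
| $v(r),\ \beta(r)$ | Mean speed and bias of interfaces | 2.1 |
| $\varphi_t$ | Brownian system | 2.4 |
| $\zeta_t$ | Droplet | 3.1 |
| $\Sigma_i,\ h$ | Inserted shape, delay | 3.3 |
| $L,\ \lambda$ | Stopping scale, $\delta L^2$ | 4 |
| $\psi(t,T)$ | Worst-case probability of disagreement | 4.1 |
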